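# Spin parameters for the cohomological discrete spectrum of GSp(2g)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weselmann classified cohomological packets in the discrete spectrum of $\mathrm{Sp}_{2g}/\mathbb Q$ by their lifts to $\mathrm{PGL}_{2g+1}$. We extend this classification and its converse to $\mathrm{GSp}_{2g}$, with $\mathrm{GSpin}_{2g+1}$-valued Galois representations as parameters. We construct these representations in every genus and level, with no local hypothesis. Over $\mathbb Q$, this removes the Steinberg hypothesis of Kret–Shin and the level one hypothesis of Taïbi from their existence theorems. The main new ingredient is that, on a definite inner form, eigenforms that are Steinberg at $p$ are $p$-adically dense.

## 1. Results

### 1.1 Notation

Fix $g\ge2$, a prime $p$, and an isomorphism $\iota:\mathbb C\simeq\overline{\mathbb Q}_p$. Put $\Gamma=\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$. Frobenius elements are geometric. The cyclotomic character $\varepsilon$ corresponds to $|\cdot|$ and has Hodge–Tate weight $1$.

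Let $G=\mathrm{GSp}_{2g}$, with similitude character $\nu$. Its dual group $\widehat G=\mathrm{GSpin}_{2g+1}$ has centre $\mathbb G_m$. It comes with the projection $\mathrm{std}:\widehat G\to \mathrm{SO}_{2g+1}$, the faithful $2^g$-dimensional representation $\mathrm{spin}$, and the norm $\mathcal N:\widehat G\to\mathbb G_m$, which is $z\mapsto z^2$ on the centre.

Let $\lambda=(s_1,\dots,s_g;w)$ be integers with $s_1>\dots>s_g>0$ and $w\equiv\sum s_i \pmod 2$. These tuples are the regular dominant characters of the diagonal torus of $G$: the restriction to the torus of $\mathrm{Sp}_{2g}$ is $(s_i)$, and the restriction to the centre is $w$.

An automorphic representation $\pi$ of $G(\mathbb A)$ has *weight $\lambda$* if its infinitesimal character is $\lambda$. It is *discrete* if a twist by a power of $|\nu|$ lies in the discrete spectrum. A discrete $\pi$ has such a weight exactly when $\pi\otimes|\nu|^{g(g+1)/4}$ is cohomological [SR]. Write $c(\pi_\ell)$ for the Satake parameter. As in [W], a *packet* is a class of discrete representations that are isomorphic at almost all places.

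Let $\Psi(\lambda)$ be the set of unordered formal sums $\psi=\pi_1[n_1]\boxplus\dots\boxplus\pi_r[n_r]$ such that:

* $\pi_i$ is a self-dual cuspidal representation of some $\mathrm{GL}_{m_i}(\mathbb A)$, orthogonal if $n_i$ is odd and symplectic if $n_i$ is even;
* the isobaric sum of all $\pi_i|\det|^{(n_i-1)/2-j}$, for $0\le j<n_i$, is a representation of $\mathrm{PGL}_{2g+1}(\mathbb A)$ with infinitesimal character $\{0,\pm s_1,\dots,\pm s_g\}$.

These are the families of octuples of [W], with the auxiliary entries omitted. By [BLGGT, Thm. 2.1.1], each $\psi$ has a semisimple Galois representation $r_\psi:\Gamma\to\mathrm{GL}_{2g+1}(\overline{\mathbb Q}_p)$. It is de Rham at $p$, with Hodge–Tate weights $0,\pm s_i$.

### 1.2 Previous results

The classification for $\mathrm{Sp}_{2g}$ reads as follows.

**Theorem 0.** *Weak lifting is a bijection from the packets of $\mathrm{Sp}_{2g}$ with infinitesimal character $(s_i)$ to $\Psi(\lambda)$.*

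Weselmann's main theorem and its converse [W, Thms. 5.3, 5.4] give this for representations that contribute to the alternating sum of the cohomology. The full statement, with multiplicities, follows from Arthur [Ar, Thm. 1.5.2] and [AMR]. The remaining inputs to Arthur's work are supplied by [AGIKMS] and [HD].

Siegel modular varieties carry Hecke operators for $G$, and $\psi$ does not determine their eigenvalues. Even together with the central character, it determines each $c(\pi_\ell)$ only up to a sign depending on $\ell$. For $g=2$ this problem is solved, by Taylor, Laumon and Weissauer on the Galois side and by Arthur and Gee–Taïbi on the automorphic side (see the introduction of [KS]). For general $g$, the best results I know are these.

* **Xu** [X] describes the discrete spectrum of $G$ above $\psi$ when all $n_i=1$. It consists of the twists of one packet. He does not construct Galois representations.
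* **Kret and Shin** [KS] construct $\widehat G$-valued Galois representations for cohomological cuspidal representations with a twisted Steinberg component, over any totally real field. They expect the Steinberg hypothesis to be superfluous and leave its removal open.
* **Taïbi** [Ta] constructs them in level one, in particular for Siegel cusp forms with $k_g\ge g+1$. He names the problem of distinguishing the lifts of a given $\psi$ as one of the obstacles in general level [Ta, §1.3].

### 1.3 New results

A discrete $\pi$ of weight $\lambda$ *lies over* $\psi$ if $\mathrm{std}\,c(\pi_\ell)$ is the Satake parameter of $\psi$ for almost all $\ell$. A *spin parameter over $\psi$* is a continuous homomorphism $\rho:\Gamma\to\widehat G(\overline{\mathbb Q}_p)$ such that $\mathrm{std}\circ\rho\simeq r_\psi$ and $(\mathcal N\circ\rho)\,\varepsilon^{-w}$ has finite order. Consider the condition

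$$\rho\text{ is unramified at }\ell\quad\text{and}\quad\rho(\mathrm{Frob}_\ell)_{\rm ss}\in\iota\,c(\pi_\ell).\tag{1}$$

**Theorem 1.**

**(a) Lifting.** *Every discrete $\pi$ of weight $\lambda$ lies over a unique $\psi\in\Psi(\lambda)$. There is a spin parameter $\rho_\pi$ over $\psi$ satisfying (1) at every $\ell\nmid 2p$ where $\pi$ is unramified. The representation $\mathrm{spin}\circ\rho_\pi$ is de Rham at $p$, with Hodge–Tate weights $(w\pm s_1\pm\dots\pm s_g)/2$.*

**(b) Converse.** *Every spin parameter over any $\psi\in\Psi(\lambda)$ satisfies (1), at almost all $\ell$, for some discrete $\pi$ of weight $\lambda$. Thus the packets of weight $\lambda$ correspond bijectively to spin parameters, taken up to equality of almost all semisimple Frobenius classes.*

**(c) Fibres.** *The packets of weight $\lambda$ over $\psi$ form exactly one orbit under twisting by Dirichlet characters. The stabilizer is finite. It consists of the $\chi$ with $\chi^2=1$ such that the Satake parameter of $\psi$ has the eigenvalue $-1$ at almost every $\ell$ with $\chi(\ell)=-1$.*

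Endoscopic, CAP and residual representations are all included. Theorem 1 is deduced from Theorem 0 and the following existence theorem.

**Theorem 2.**

**(a)** *Let $\pi$ be any automorphic representation of $G(\mathbb A)$ of weight $\lambda$. There is a continuous semisimple $\rho_\pi:\Gamma\to\widehat G(\overline{\mathbb Q}_p)$ satisfying (1) at every $\ell\nmid2p$ where $\pi$ is unramified.*

**(b)** *The same holds for every holomorphic Siegel eigenform of genus $g$, of any level and any integral scalar or vector weight, cohomological or not. Here Satake parameters are normalized as in §2.*

Part (a) is the existence and Frobenius compatibility statement of the Buzzard–Gee conjecture for $G/\mathbb Q$ in regular weight. The prime $\ell=2$ is excluded only because it is excluded in [KS, Thm. A]. I make no claim about ramified primes $\ell$, or about multiplicities inside a packet.

### 1.4 Method

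Scholze's theorem reduces Theorem 2(a) to holomorphic forms. Evaluating a holomorphic form on lifts of a supersingular abelian variety gives a $p$-adic automorphic form on a definite inner form of $G$. This idea is due to Serre, and was developed by Ghitza [Gh] modulo $p$ and by Howe [Ho] $p$-adically in genus one.

On the definite group we prove that forms which are Steinberg at $p$ are dense (Theorem 4.1). This reduces everything to Kret–Shin. Density of *supercuspidal* forms is known from the theory of types [EP, FS]. For the Steinberg representation we instead use an Euler characteristic and a limit formula for Iwasawa modules. That formula is a weight-aspect analogue of M. Harris's formula for growing level; see [Fu] for related bounds for products of $\mathrm{SL}_2$.

## 2. Limits of eigensystems

Let $N\ge3$ be prime to $p$, and let $K^p\subset G(\mathbb A_f^p)$ be the principal congruence subgroup of level $N$. Let $S$ be the set of primes dividing $2Np$, and let $\Gamma_S$ be the Galois group of the maximal extension of $\mathbb Q$ unramified outside $S\cup\{\infty\}$. Put

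$$\mathbb T=\bigotimes_{\ell\notin S}\mathbb Z_p[G(\mathbb Z_\ell)\backslash G(\mathbb Q_\ell)/G(\mathbb Z_\ell)].$$

An *eigensystem* is a $\mathbb Z_p$-algebra map $\theta:\mathbb T\to\overline{\mathbb Q}_p$ whose image is finite over $\mathbb Z_p$. Through $\iota$, it defines unramified representations $\pi_\ell(\theta)$. Put

$$c_\ell(\theta)=\iota\, c\big(\pi_\ell(\theta)\otimes|\nu|^{-g(g+1)/4}\big).$$

The half-sum of the positive roots differs from $\frac{g(g+1)}4\nu$ by an integral character. So this normalization of the Satake isomorphism is defined over $\mathbb Z[1/\ell]$ [Gr1, §8]. Hence, for each algebraic representation $\xi$ of $\widehat G$, there is $T_{\ell,\xi}\in\mathbb T$ with

$$\theta(T_{\ell,\xi})=\operatorname{tr}\xi(c_\ell(\theta))\quad\text{for all }\theta .$$

Call $\theta$ *Galois* if there is a continuous semisimple $\rho_\theta:\Gamma_S\to\widehat G(\overline{\mathbb Q}_p)$ with $\rho_\theta(\mathrm{Frob}_\ell)_{\rm ss}\in c_\ell(\theta)$ for all $\ell\notin S$. This property is preserved by contragredients, by twists by integral powers of $|\nu|$, and by twists by Dirichlet characters unramified outside $S$. In particular it does not depend on the usual choices in normalizing Hecke operators.

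For a set $\Sigma$ of eigensystems, the *$\Sigma$-topology* on $\mathbb T$ is the weakest topology making all members of $\Sigma$ continuous.

**Lemma 2.1.** *If all members of $\Sigma$ are Galois, then so is every eigensystem $\theta_0$ that is continuous for the $\Sigma$-topology.*

*Proof.* Let $R$ be the closure of the image of $\mathbb T$ in the compact ring $\prod_{\theta\in\Sigma}\theta(\mathbb T)$. Then $\theta_0$ extends continuously to $R$. For each $\xi$, the continuous function

$$a_\xi(\gamma)=\big(\operatorname{tr}\xi(\rho_\theta(\gamma))\big)_{\theta\in\Sigma}$$

sends $\mathrm{Frob}_\ell$ to the image of $T_{\ell,\xi}$. By Chebotarev's theorem it takes values in $R$.

Let $R'\subset\prod_\Sigma\overline{\mathbb Q}_p$ be generated over $R[1/p]$ by the elements

$$\big(f(\rho_\theta(\gamma_1),\dots,\rho_\theta(\gamma_n))\big)_\theta,\qquad n\ge1,\quad f\in\mathbb Q[\widehat G^n]^{\widehat G},\quad \gamma_i\in\Gamma_S.\tag{2}$$

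Choose an embedding $\xi_0:\widehat G\to\mathrm{SL}_m$. By Vinberg [Vi], $\mathbb Q[\widehat G^n]^{\widehat G}$ is finite over the image of $\mathbb Q[\mathrm{SL}_m^n]^{\mathrm{SL}_m}$. By Procesi's theorem, the latter ring is generated by traces of words. So $R'$ is integral over $R[1/p]$, and $\theta_0$ extends to a homomorphism $R'\to\overline{\mathbb Q}_p$.

Applying this extension to (2) gives a $\widehat G$-pseudocharacter of the abstract group $\Gamma_S$. By V. Lafforgue's theorem [BHKT, Thm. 4.5], it comes from a semisimple homomorphism $\rho:\Gamma_S\to\widehat G(\overline{\mathbb Q}_p)$. In particular $\operatorname{tr}(\xi\circ\rho)=\theta_0\circ a_\xi$ for all $\xi$.

The trace form is nondegenerate on the semisimple algebra spanned by $\xi_0\rho(\Gamma_S)$. So the entries of $\xi_0\rho(\gamma)$ are linear combinations of finitely many continuous functions $\gamma\mapsto\theta_0(a_{\xi_0}(\gamma\gamma_j))$. Hence $\rho$ is continuous. Characters separate semisimple classes, so $\rho(\mathrm{Frob}_\ell)_{\rm ss}\in c_\ell(\theta_0)$. ∎

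## 3. A limit formula in the weight aspect

Let $D$ be the quaternion algebra over $\mathbb Q$ ramified at $p$ and $\infty$. Let $*$ be a positive involution of $B=M_g(D)$. Define algebraic groups over $\mathbb Q$ by

$$I=\{x\in B^\times: x^*x=\nu(x)\in\mathbb G_m\},\qquad U=\ker\nu .$$

They are inner forms of $G$ and $\mathrm{Sp}_{2g}$. The group $U(\mathbb R)$ is compact, and $U(\mathbb Q_p)$ is not compact because $g\ge2$. Put $d=\dim U$ and $B_p=B\otimes\mathbb Q_p$.

Let $\mathcal P_n\subset\mathbb Q_p[I^{\rm ad}]$ be the span of the products of at most $n$ matrix coefficients of the conjugation action on $B_p$. It is an algebraic representation under right translation. Some $d$ of these coefficients are algebraically independent, so

$$\dim\mathcal P_n\ge n^d/d!.\tag{3}$$

For a compact $p$-adic Lie group $K$, put $\Lambda(K)=\mathbb Z_p[[K]][1/p]$. This is a left and right Noetherian ring.

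Fix a uniform open subgroup $K_1\subset U(\mathbb Q_p)$. It is torsion-free, so it is also an open subgroup of $I^{\rm ad}(\mathbb Q_p)$. Let $\mathfrak m$ be the maximal ideal of $\Omega=\mathbb F_p[[K_1]]$. We use these standard facts [DDMS, Ch. 7]:

* $\Lambda_1=\Lambda(K_1)$ is a domain;
* $\mathrm{gr}_{\mathfrak m}\Omega=\mathbb F_p[X_1,\dots,X_d]$;
* $\mathfrak m^{dp^k}$ maps to zero in $\mathbb F_p[K_1/K_1^{p^k}]$.

**Lemma 3.1.** *If $0\ne f\in\Lambda_1$, then $\dim\ker(f\mid\mathcal P_n)=O(n^{d-1})$.*

*Proof.* Choose a $*$-stable order $\mathcal O\subset B_p$. Put

$$\mathfrak u=\{X\in\mathcal O:X^*=-X\},\qquad U(k)=U(\mathbb Q_p)\cap(1+p^k\mathcal O).$$

For $k\ge2$, the Cayley map $\mathrm{cay}(X)=(1+X/2)(1-X/2)^{-1}$ is a bijection $p^k\mathfrak u\to U(k)$. Fix $k_0\ge2$ and $k_1$ with $K_1^{p^{k_1}}\subset U(k_0)\subset K_1$.

Let $\varphi\in\mathcal P_n$ satisfy $\varphi(K_1)\subset\mathbb Z_p$. Take $x\in K_1$ and $X\in p^{k_0}\mathfrak u$. Let $\Delta(z)$ be the determinant of left multiplication by $1-zX/2$ on $B_p$. Then $\Delta(z)\equiv1\pmod p$ for $z\in\mathbb Z_p$.

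Both $\Delta(z)$ and $\Delta(z)\mathrm{cay}(zX)$ are polynomial in $z$, of degree at most $4g^2$. Conjugation by $u\in U$ is $y\mapsto uyu^*$, which is quadratic in $u$. Therefore

$$Q(z)=\Delta(z)^{2n}\,\varphi(x\,\mathrm{cay}(zX))$$

is a polynomial of degree at most $8g^2n$, and it maps $\mathbb Z_p$ to $\mathbb Z_p$.

Let $k$ be minimal with $p^k>8g^2n$. Then $Q$ is a $\mathbb Z_p$-linear combination of the $\binom zi$ with $i<p^k$. Hence $Q(p^k)\equiv Q(0)\pmod p$. As $x$ and $X$ were arbitrary, $\varphi\bmod p$ is right invariant under $U(k_0+k)$, and hence under $K_1^{p^{k_1+k}}$. So, as a functional on $\Omega$, it kills $\mathfrak m^e$ with $e=dp^{k_1+k}=O(n)$.

Scale $f$ so that it lies in $\mathbb Z_p[[K_1]]$ and has nonzero reduction $\bar f\in\Omega$. If $f\varphi=0$, then $\varphi\bmod p$ also kills $\Omega\bar f$.

Since $K_1$ is Zariski dense, $\mathcal P_n$ embeds in $C(K_1,\mathbb Q_p)$. The lattice $\ker(f\mid\mathcal P_n)\cap C(K_1,\mathbb Z_p)$ is saturated in $C(K_1,\mathbb Z_p)$, so its reduction injects into $C(K_1,\mathbb F_p)$. Thus

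$$\dim\ker(f\mid\mathcal P_n)\le\dim\Omega/(\Omega\bar f+\mathfrak m^e)\le\dim\big(\mathbb F_p[X_1,\dots,X_d]/(\mathrm{gr}\bar f)\big)_{<e}=O(e^{d-1}).\qquad∎$$

**Proposition 3.2.** *Let $K\subset I^{\rm ad}(\mathbb Q_p)$ be a compact open subgroup containing $K_1$. For every finitely generated left $\Lambda(K)$-module $M$,*

$$\lim_{n\to\infty}\frac{\dim\operatorname{Hom}_{\Lambda(K)}(M,\mathcal P_n)}{\dim\mathcal P_n}=\frac{\operatorname{rank}_{\Lambda_1}M}{[K:K_1]}.$$

*Proof.* Write $\Lambda=\Lambda(K)$ and $h_n(M)=\dim\operatorname{Hom}_\Lambda(M,\mathcal P_n)$.

Suppose first that $M$ has $\Lambda_1$-rank zero. Then it is a quotient of a finite sum of modules $\Lambda_1/\Lambda_1f$ with $f\ne0$. Lemma 3.1 and (3) give $h_n(M)=o(\dim\mathcal P_n)$.

For the general case, note that a finite normal subgroup of $K$ is centralized by an open subgroup. That subgroup is Zariski dense in the adjoint group, so the finite subgroup is trivial. By Ardakov–Brown [AB], $\mathbb Z_p[[K]]$ is prime when $K$ has no nontrivial finite normal subgroup. So by Goldie's theorem, $\Lambda$ has a simple Artinian two-sided ring of fractions $\mathcal Q$.

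Consequently $\mathcal Q\otimes M^b\simeq\mathcal Q^a$ for some $a\ge0$ and $b\geq1$. Clearing denominators gives maps

$$\Lambda^a\to M^b,\qquad M^b\to\Lambda^a$$

that become isomorphisms over $\mathcal Q$. Their kernels and cokernels are quotients of finite sums of modules $\Lambda/\Lambda c$, where $c$ is not a zero divisor. Such a module has $\Lambda_1$-rank zero, because right multiplication by $c$ is an injective $\Lambda_1$-linear endomorphism of $\Lambda$. It follows that $b\operatorname{rank}_{\Lambda_1}M=a[K:K_1]$.

Apply $\operatorname{Hom}_\Lambda(-,\mathcal P_n)$ to the two maps, and use the rank zero case for their cokernels. This gives

$$b\,h_n(M)\le a\dim\mathcal P_n+o(\dim\mathcal P_n),\qquad a\dim\mathcal P_n\le b\,h_n(M)+o(\dim\mathcal P_n).$$

So the limit is $a/b$. ∎

## 4. Steinberg forms are dense

Identify $I(\mathbb A_f^p)$ with $G(\mathbb A_f^p)$ through an isomorphism of algebras with involution. Put

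$$Y=I(\mathbb Q)\backslash I(\mathbb A_f)/K^p,\qquad C=C(Y,\mathbb Q_p).$$

The Banach space $C$ has commuting actions of $I(\mathbb Q_p)$ and $\mathbb T$. A compact open subgroup $K\subset I(\mathbb Q_p)$ has finitely many orbits on $Y$, with finite stabilizers [Gr2]. The stabilizers are trivial because $N\ge3$. So $C\simeq C(K,\mathbb Q_p)^h$ as a representation of $K$, where $h=|Y/K|$.

Let $\widehat{\mathbb T}$ be the inverse limit, over $K$ and $m$, of the images of $\mathbb T$ in $\operatorname{End}C(Y/K,\mathbb Z/p^m)$. This compact ring acts faithfully on $C$, with continuous orbit maps.

For an algebraic representation $V$ of $I_{\mathbb Q_p}$, the finite-dimensional space $(C\otimes V)^K$ is a space of algebraic modular forms. By [Gr2], after extending scalars to $\mathbb C$ through $\iota$, it becomes

$$\bigoplus_\Pi\Big((\Pi_\infty\otimes V)^{I(\mathbb R)}\otimes\Pi_p^K\otimes(\Pi_f^p)^{K^p}\Big)^{\oplus m(\Pi)}.\tag{4}$$

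Here $\Pi$ runs over the automorphic representations of $I(\mathbb A)$, with multiplicities $m(\Pi)$. Each $\Pi$ that contributes for some $K$ and $V$ has an eigensystem $\theta_\Pi$. This extends continuously to $\widehat{\mathbb T}$, and $t\in\widehat{\mathbb T}$ acts on the $\Pi$-summand by $\theta_\Pi(t)$.

Let $\Sigma_{\rm St}$ be the set of those $\theta_\Pi$ for which $\Pi_p$ is a character twist of the Steinberg representation.

**Theorem 4.1.** *The map $\widehat{\mathbb T}\to\prod_{\theta\in\Sigma_{\rm St}}\theta(\mathbb T)$ is injective.*

*Proof.* Let $\sigma$ run over the faces of a chamber in the building of $U(\mathbb Q_p)$, and let $P_\sigma$ be the stabilizer of $\sigma$. We use two classical facts, due to Casselman and Serre respectively (see [Ko, §§1–2] and [Se, §3]).

* **(E1)** If $\tau$ is an irreducible unitary representation of $U(\mathbb Q_p)$ that is neither trivial nor Steinberg, then $\sum_\sigma(-1)^{\dim\sigma}\dim\tau^{P_\sigma}=0$.
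* **(E2)** $\sum_\sigma(-1)^{\dim\sigma}\operatorname{vol}(P_\sigma)^{-1}\ne0$.

Put $K_\sigma=\mathbb Z_p^\times P_\sigma$ and $\bar K_\sigma=K_\sigma/\mathbb Z_p^\times=P_\sigma/\{\pm1\}$. These are compact open subgroups of $I(\mathbb Q_p)$ and $I^{\rm ad}(\mathbb Q_p)$. Choose the group $K_1$ of §3 inside all the $P_\sigma$.

Suppose that $t\ne0$ lies in the kernel.

*Step 1: choice of weights.* Fix one $\sigma$. Polynomial functions are dense in $C(K_\sigma,\mathbb Q_p)$. So $t$ is nonzero on some finite-dimensional $K_\sigma$-stable subspace of $C$ that is the restriction of an algebraic representation $W^\vee$. The inclusion $W^\vee\to C$ is an element of $(C\otimes W)^{K_\sigma}$ not killed by $t$. Hence $t$ is nonzero on

$$C'=(C\otimes W)^{\mathbb Z_p^\times}.$$

We estimate in two ways the integer

$$e_n=\sum_\sigma(-1)^{\dim\sigma}\operatorname{rank}\big(t\mid(C\otimes W\otimes\mathcal P_n)^{K_\sigma}\big).$$

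*Step 2: $e_n$ is bounded.* By (4), $e_n$ is a sum over the $\Pi$ with $\theta_\Pi(t)\neq0$. The term of $\Pi$ contains the factor $\sum_\sigma(-1)^{\dim\sigma}\dim\Pi_p^{K_\sigma}$.

The restriction of $\Pi_p$ to $U(\mathbb Q_p)$ is a finite sum of irreducible unitary representations. By (E1) and Clifford theory, the factor vanishes unless $\Pi_p$ is a character or a twist of Steinberg. The second case is excluded because $\theta_\Pi(t)\ne0$.

In the first case $\Pi$ is one-dimensional, by strong approximation. So $\Pi_\infty=\nu^a$ for an integer $a$. The action of the centre on $W$ leaves finitely many possible $a$, and hence finitely many $\Pi$, independently of $n$. For each of them,

$$\dim(\nu^a\otimes W\otimes\mathcal P_n)^I\le\dim(\nu^a\otimes W\otimes\mathbb Q_p[I])^I=\dim W.$$

Thus $e_n=O(1)$.

*Step 3: $e_n$ is unbounded.* The map $F\mapsto(k\mapsto kF(k))$ identifies $C(K_\sigma,\mathbb Q_p)\otimes W$ with a sum of copies of $C(K_\sigma,\mathbb Q_p)$. So, for every $\sigma$, the space $C'$ is a finite sum of copies of $C(\bar K_\sigma,\mathbb Q_p)$. Its continuous dual $\mathcal E$ is therefore finite free over $\Lambda(\bar K_\sigma)$, and

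$$(C\otimes W\otimes\mathcal P_n)^{K_\sigma}=(C'\otimes\mathcal P_n)^{\bar K_\sigma}=\operatorname{Hom}_{\Lambda(\bar K_\sigma)}(\mathcal E,\mathcal P_n).$$

Let $t$ act on $\mathcal E$ by transposition. The kernel of $t$ on the displayed space is $\operatorname{Hom}_{\Lambda(\bar K_\sigma)}(\mathcal E/t\mathcal E,\mathcal P_n)$. Applying Proposition 3.2 to $\mathcal E$ and to $\mathcal E/t\mathcal E$ gives

$$\lim_{n\to\infty}\frac{e_n}{\dim\mathcal P_n}=\operatorname{rank}_{\Lambda_1}(t\mathcal E)\cdot\sum_\sigma\frac{(-1)^{\dim\sigma}}{[\bar K_\sigma:K_1]}.$$

The first factor is positive, because $t\mathcal E$ is a nonzero submodule of a free module over the domain $\Lambda_1$. The second factor is nonzero by (E2). This contradicts Step 2. ∎

We now use two results of Kret and Shin.

* **Transfer** [KS, Prop. 6.3]. Let $\Pi$ be an automorphic representation of $I(\mathbb A)$ that is cohomological at infinity, unramified outside $S$, and an unramified twist of Steinberg at $p$. Then there is a cohomological cuspidal representation $\pi'$ of $G(\mathbb A)$ that is a twist of Steinberg at $p$, with $\pi'_\ell\simeq\Pi_\ell$ for all $\ell\notin S$. (This is the comparison of trace formulas with Euler–Poincaré functions at $p$ and $\infty$.)
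* **Galois representations** [KS, Thm. A]. Let $\pi'$ be a cohomological cuspidal representation of $G(\mathbb A)$ that is a twist of Steinberg at some prime. Then $\pi=\pi'\otimes|\nu|^{-g(g+1)/4}$ has a Galois representation satisfying (1) at every $\ell\nmid2p$ where $\pi$ is unramified. There is no restriction on the coefficient prime $p$.

A twist by a Dirichlet character of $p$-power conductor turns any twist of Steinberg at $p$ into an unramified twist. So every member of $\Sigma_{\rm St}$ is Galois.

**Corollary 4.2.** *Let $L$ be a complete valued extension of $\mathbb Q_p$. If an eigensystem $\theta$ with values in $L$ has a nonzero eigenvector $F\in C(Y,L)$, then $\theta$ is Galois.*

*Proof.* Scale $F$ to have supremum norm $1$. For each $m$, the function $F\bmod p^m$ factors through some $Y/K$. If $t\in\mathbb T$ kills $C(Y/K,\mathbb Z/p^m)$, it follows that $|\theta(t)|\le|p|^m$. So $\theta$ extends continuously to $\widehat{\mathbb T}$.

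Since $\widehat{\mathbb T}$ is compact, the injection of Theorem 4.1 is a homeomorphism onto its image. Thus $\theta$ is continuous for the $\Sigma_{\rm St}$-topology, and Lemma 2.1 applies. ∎

## 5. Holomorphic forms: proof of Theorem 2(b)

Fix $a\ge0$. Let $\mathcal Z$ be the finite type $\mathbb Z_p$-scheme classifying tuples $(A,\mu,\eta K^p,\alpha,\omega)$ up to prime-to-$p$ quasi-isogeny, where:

* $A$ is an abelian scheme of dimension $g$, and $\mu$ is a prime-to-$p$ polarization up to scalars;
* $\eta K^p$ is a $K^p$-level structure;
* $\alpha$ is a $2g$-tuple of sections of $A[p^a]$;
* $\omega$ is a basis of the invariant differentials of $A$.

Let $Z$ be the open subscheme of the generic fibre on which $\alpha$ is a symplectic basis up to a multiplier. Through $\iota$, a Siegel modular form $f$ of level $Np^a$ is a vector-valued regular function on $Z_{\overline{\mathbb Q}_p}$. Its weight prescribes how it depends on $\omega$. The double coset $K^phK^p=\bigsqcup h_iK^p$ acts by summing over the substitutions $\eta\mapsto\eta h_i$.

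Let $f\ne0$ be an eigenform for $\mathbb T$, with eigenvalues $\theta_f$. They lie in a finite extension of $\mathbb Q_p$, since the forms of given weight and level form a finite-dimensional space defined over $\mathbb Q_p$.

**Proposition 5.1.** *For a suitable group $I$ as in §3 and a suitable $L$, the character $\theta_f$ has a nonzero eigenvector in $C(Y,L)$.*

*Proof. Step 1: a point where $f$ is nonzero.* Let $\breve{\mathbb Z}_p$ be the ring of Witt vectors of $\overline{\mathbb F}_p$. The Siegel scheme of level $N$ is smooth over $\breve{\mathbb Z}_p$. So the lifts of one supersingular point are Zariski dense in a geometric component of the generic fibre.

The Siegel variety of level $Np^a$ is finite étale over that generic fibre. The group $G(\mathbb Z/Np^a)$ permutes its geometric components transitively, without changing the abelian variety. So points with supersingular reduction are Zariski dense in it.

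Hence there are a finite extension $L$ of $\breve{\mathbb Z}_p[1/p]$, over which $f$ is defined, and a tuple $(A,\mu,\eta,\alpha,\omega)$ over $\mathcal O_L$, such that the special fibre $A_0$ is supersingular and $f(A,\mu,\eta,\alpha,\omega)\neq0$.

Define $I$ using $B=\operatorname{End}(A_0)\otimes\mathbb Q\simeq M_g(D)$ and the Rosati involution. Since $A_0$ is supersingular, $\eta$ identifies $I(\mathbb A_f^p)$ with $G(\mathbb A_f^p)$. For the same reason, $\operatorname{End}(A_0)\otimes\mathbb Z_p=\operatorname{End}(A_0[p^\infty])$. Put

$$J=I(\mathbb Q_p)\cap\operatorname{Aut}(A_0[p^\infty]),$$

a compact open subgroup of $I(\mathbb Q_p)$.

*Step 2: the function.* Let $j\in J$. The Serre–Tate theorem [Ka, Thm. 1.2.1] gives a formal lift $A_j$ of $A_0$, with an isomorphism $\beta_j:A[p^\infty]\to A_j[p^\infty]$ that reduces to $j$. Since $j$ preserves the polarization up to $\mathbb Z_p^\times$, the polarization of $A_0$ lifts to a polarization $\mu_j$. So $A_j$ is an abelian scheme over $\mathcal O_L$. Its prime-to-$p$ Tate modules are those of $A_0$.

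Transport $\alpha$ and $\omega$ along $\beta_j$ to obtain $\alpha_j$ and $\omega_j$. Define

$$F(j,h)=f(A_j,\mu_j,\eta h,\alpha_j,\omega_j),\qquad j\in J,\quad h\in G(\mathbb A_f^p)/K^p.$$

Let $\gamma\in I(\mathbb Q)\cap J$. By Serre–Tate, $\gamma$ lifts to a prime-to-$p$ quasi-isogeny $A_j\to A_{\gamma j}$ that induces $\beta_{\gamma j}\beta_j^{-1}$. It carries the tuple for $(j,h)$ to the tuple for $(\gamma j,\gamma h)$. Therefore $F$ is a function on

$$(I(\mathbb Q)\cap J)\backslash\big(J\times G(\mathbb A_f^p)\big)/K^p.$$

This is an open and closed subset of $Y$, stable under the Hecke correspondences in $\mathbb T$. Extend $F$ by zero to $Y$. By construction $F(1,1)\ne0$, and $tF=\theta_f(t)F$ for all $t\in\mathbb T$.

*Step 3: continuity.* Fix $m$. By Drinfeld's rigidity lemma [Ka, Lemma 1.1.3], there is $c$ such that every element of $p^c\operatorname{End}(A_0[p^\infty])$ lifts to an endomorphism of $A[p^\infty]$ over $\mathcal O_L/p^m$.

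Let $u\in J$ satisfy $u\equiv1\pmod{p^{c+m+a}}$. Then $u$ lifts over $\mathcal O_L/p^m$ to an automorphism $\tilde u\equiv1\pmod{p^{m+a}}$. This automorphism fixes $\alpha$ and $\omega$ modulo $p^m$. The map $\beta_j\tilde u\beta_{ju}^{-1}$ reduces to the identity of $A_0[p^\infty]$. By Serre–Tate, it comes from an isomorphism between the tuples for $(ju,h)$ and $(j,h)$ over $\mathcal O_L/p^m$.

So, for each $h$, the map $J\to\mathcal Z(\mathcal O_L)$ is $p$-adically continuous. Its image lies in $Z(L)$, where $f$ is continuous. Any nonzero coordinate of $F$ is the required eigenvector. ∎

The elements of $\mathbb T$ have norm at most $1$ on $C(Y,L)$. So $\theta_f$ takes integral values and is an eigensystem. By Corollary 4.2 it is Galois.

**Auxiliary primes.** To arrange $N\ge3$, we may have had to multiply the level by an auxiliary prime $q$. Repeat the construction with another prime $q'$, obtaining semisimple representations $\rho$ and $\rho'$. By Chebotarev and Brauer–Nesbitt, $\xi\circ\rho\simeq\xi\circ\rho'$ for every $\xi$. So $\rho$ is also unramified at $q$, with the correct Frobenius class. This proves Theorem 2(b). ∎

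## 6. Proof of Theorem 2(a)

Let $X_K$ be the complex Siegel variety for $G$ of level $K$. Let $\Sigma_{\rm hol}$ be the set of eigensystems of scalar-valued cusp forms of level $K^pK_p$, for all positive weights and all $K_p$. They are Galois by §5.

The algebra $\mathbb T$ acts semisimply on cusp forms. So the $\Sigma_{\rm hol}$-topology is the topology that Scholze denotes by $\mathbb T_{\rm cl}$.

**Theorem** (Scholze [Sch, Thm. IV.3.1]). *Every element of*

$$\widetilde H^b_c(\mathbb Z/p^m)=\varinjlim_{K_p}H_c^b(X_{K^pK_p},\mathbb Z/p^m)$$

*has an annihilator in $\mathbb T$ that is open for the $\Sigma_{\rm hol}$-topology.*

Scholze writes his Chapter IV for $\mathrm{Sp}_{2g}$. Our varieties are finite disjoint unions of his, and his proof applies unchanged to the Hecke operators of $G$, for the following reason.

His comparison theorem IV.2.1 is compatible with pullback and trace in the tame level. It reduces the assertion to Čech cochains of cuspidal functions modulo $p^m$, for the cover given by the Plücker coordinates of the Hodge–Tate period map. Multiplying by high powers of these coordinates turns the components of such a cochain into reductions of classical cusp forms. The only further property required of a Hecke correspondence is that it preserve these coordinates, as sections of the Hodge line bundle. This is proved for all of $\mathrm{GSp}_{2g}(\mathbb A_f^p)$ in [Sch, Thm. III.1.2].

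### Cuspidal representations

Let $\pi$ be cuspidal of weight $\lambda$. Choose $K=K^pK_p$ with $\pi_f^K\ne0$, such that $N$ is divisible only by ramified primes of $\pi$ and at most one auxiliary prime. The auxiliary prime is removed at the end, as in §5.

The representation $\pi\otimes|\nu|^{g(g+1)/4}$ is cuspidal and cohomological. By Borel [Bo], its eigensystem $\theta$ occurs in $H^i_c(X_K,\mathcal V)\otimes\overline{\mathbb Q}_p$ for some $i$. Here $\mathcal V$ is a $K_p$-stable $\mathbb Z_p$-lattice in an algebraic representation of $G$.

Fix $m$. There is a $\mathbb T$-equivariant Hochschild–Serre spectral sequence

$$H^a\big(K_p,\widetilde H_c^b(\mathbb Z/p^m)\otimes\mathcal V\big)\Longrightarrow H_c^{a+b}(X_K,\mathcal V/p^m).$$

A continuous cochain takes finitely many values, so every element on the left has an open annihilator. The finite module $H^i_c(X_K,\mathcal V/p^m)$ has a filtration whose $i+1$ graded pieces are subquotients of terms on the left. So there is an open ideal $\mathfrak a$ such that $\mathfrak a^{i+1}$ kills this module.

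Then $\mathfrak a^{i+1}$ also kills the submodule $H^i_c(X_K,\mathcal V)/p^m$. It follows that

$$|\theta(t)|\le|p|^{m/(i+1)}\qquad\text{for all }t\in\mathfrak a.$$

As $m$ was arbitrary, $\theta$ is continuous for the $\Sigma_{\rm hol}$-topology. By Lemma 2.1 it is Galois. Since $c_\ell(\theta)=\iota c(\pi_\ell)$, this proves the cuspidal case, in every genus at least $2$.

### General representations

By Langlands [La], $\pi$ is a subquotient of the normalized induction of a cuspidal representation $\tau$ of a Levi subgroup

$$M=\mathrm{GL}_{k_1}\times\dots\times\mathrm{GL}_{k_t}\times\mathrm{GSp}_{2g'},\qquad \mathrm{GSp}_0=\mathrm{GL}_1,\quad \mathrm{GSp}_2=\mathrm{GL}_2.$$

The infinitesimal character of $\tau$ is a Weyl conjugate of $\lambda$. So it is integral and regular on each factor. If $\pi_\ell$ is unramified, then so is $\tau_\ell$, and $c(\pi_\ell)$ is the image of $c(\tau_\ell)$ under $\widehat M\subset\widehat G$.

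By [HLTT, Thm. A], each general linear factor of $\tau$ has a semisimple Galois representation that matches its Satake parameters at every unramified $\ell\ne p$. If $g'\ge2$, the last factor is covered by the cuspidal case. The product of these representations, composed with $\widehat M\subset\widehat G$, is the required $\rho_\pi$. ∎

## 7. Proof of Theorem 1

**Lemma 7.1.** *Every discrete $\pi$ of weight $\lambda$ lies over a unique $\psi\in\Psi(\lambda)$, and every $\psi\in\Psi(\lambda)$ occurs.*

*Proof.* Twist by $|\nu|^{-w/2}$, so that the central subgroup $\mathbb R_{>0}$ acts trivially. Let $K(n)\subset G(\widehat{\mathbb Z})$ be a principal congruence subgroup. Let $x$ run over representatives of $(\mathbb Z/n)^\times$ in $\prod_{\ell\mid n}\mathbb Z_\ell^\times$. Since $\mathbb A^\times=\mathbb Q^\times\times\mathbb R_{>0}\times\widehat{\mathbb Z}^\times$, the maps $y\mapsto y\,\mathrm{diag}(1_g,x1_g)$ give a bijection

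$$\bigsqcup_x\ \mathrm{Sp}_{2g}(\mathbb Q)\backslash \mathrm{Sp}_{2g}(\mathbb A)/\big(K(n)\cap \mathrm{Sp}_{2g}(\mathbb A_f)\big)\ \simeq\ G(\mathbb Q)\mathbb R_{>0}\backslash G(\mathbb A)/K(n).$$

It identifies the finite-dimensional spaces of square-integrable automorphic forms with infinitesimal character $(s_i)$ on the two sides. For $\ell\nmid n$, it respects the action of the spherical Hecke algebra of $\mathrm{Sp}_{2g}(\mathbb Q_\ell)$. The inclusion of that algebra into the spherical Hecke algebra of $G(\mathbb Q_\ell)$ is dual to $\mathrm{std}$.

Each eigenspace for the smaller algebras contains an eigenvector for the larger ones. So the two discrete spectra give the same families of classes in $\mathrm{SO}_{2g+1}$. Now apply Theorem 0. ∎

**Proof of (a).** Take $\rho_\pi$ from Theorem 2(a). By Chebotarev's theorem, $\mathrm{std}\circ\rho_\pi\simeq r_\psi$, and $\mathcal N\circ\rho_\pi$ corresponds to the central character of $\pi$. That character is $|\cdot|^w$ times a character of finite order. So $\rho_\pi$ is a spin parameter over $\psi$.

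Let $V$ be the restriction of $\mathrm{spin}\circ\rho_\pi$ to a decomposition group at $p$. The isomorphism

$$\mathrm{spin}\otimes\mathrm{spin}\simeq\mathcal N\otimes\bigoplus_{i=0}^g{\textstyle\bigwedge^i}\mathrm{std}\tag{5}$$

shows that $V\otimes V$ is de Rham, and gives its weights. These determine the Hodge–Tate–Sen weights of $V$, because the integral group ring of the additive group $\overline{\mathbb Q}_p$ is a domain. So the weights of $V$ are the numbers $(w\pm s_1\pm\dots\pm s_g)/2$, which are integers.

By Di Matteo [DM], if a tensor product of two nonzero representations is de Rham, then each factor is a twist of a de Rham representation by a character. For $V$, this character has integral Sen weight, so it is itself de Rham. Hence $V$ is de Rham.

**Proof of (b).** Let $\rho$ and $\rho'$ be spin parameters over $\psi$. Their projections to $\mathrm{SO}_{2g+1}$ are conjugate in $\mathrm{GL}_{2g+1}$. They are therefore conjugate in $\mathrm O_{2g+1}=\mathrm{SO}_{2g+1}\times\{\pm1\}$, and hence in $\mathrm{SO}_{2g+1}$. After conjugating $\rho'$, we thus have

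$$\rho'=\chi\rho\tag{6}$$

for a continuous character $\chi$ with values in the centre of $\widehat G$. Applying $\mathcal N$ shows that $\chi^2$ has finite order. So $\chi$ corresponds to a Dirichlet character.

By Lemma 7.1 there is a discrete $\pi$ over $\psi$. Take $\rho=\rho_\pi$ in (6). Then $\rho'$ satisfies (1) for $\pi\otimes(\chi\circ\nu)$ at almost all $\ell$.

**Proof of (c).** Let $\pi$ and $\pi'$ lie over $\psi$. Applying (6) to $\rho_\pi$ and $\rho_{\pi'}$ shows that $\pi'$ is in the packet of some $\pi\otimes(\chi\circ\nu)$. Together with Lemma 7.1, this gives exactly one orbit.

Let $c\in\widehat G$ be semisimple and let $z$ be central. If $zc$ is conjugate to $c$, then applying $\mathcal N$ gives $z=\pm1$. The representation ring of $\widehat G$ is generated by $\mathcal N^{\pm1}$, the $\bigwedge^i\mathrm{std}$, and $\mathrm{spin}$. So $-c$ is conjugate to $c$ exactly when $\operatorname{tr}\mathrm{spin}(c)=0$. By (5),

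$$(\operatorname{tr}\mathrm{spin}(c))^2=\tfrac12\,\mathcal N(c)\det(1+\mathrm{std}\,c).$$

Hence this happens exactly when $\mathrm{std}\,c$ has the eigenvalue $-1$. This gives the stated description of the stabilizer.

Finally, by Chebotarev's theorem, each $\chi$ in the stabilizer is trivial on the set $\{\gamma:\det(1+r_\psi(\gamma))\ne0\}$. This set is an open neighbourhood of $1$ in $\Gamma$, so it contains an open subgroup. The stabilizer is therefore finite. ∎
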